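\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Ill-posedness of the Euler equations with $C^1$ data]{Ill-posedness of the incompressible Euler equations with $C^1$ data down to the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q31; Secondary 35B30, 76B47}
\keywords{Euler equations, ill-posedness, non-existence, norm inflation, vortex rings}

\begin{abstract}
We prove that for generic initial data in $C^1\cap L^2(\R^3)$ the Euler equations have no finite energy solution of class $C^\alpha$, for any $\alpha>1/3$ and on any time interval. The proof rests on norm inflation from $C^1$ to $C^\alpha$, produced by stretching a thin vortex ring. In the plane at most a logarithm can be lost, and we show that the optimal loss can occur at every positive time.
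\end{abstract}

\maketitle

\section{Introduction}

The Cauchy problem for the Euler equations
\begin{equation}\label{eq:E}
u_t+u\cdot\nabla u+\nabla\pi=0,\qquad \operatorname{div}u=0,\qquad u(0)=u_0
\end{equation}
has been known since the work of Gyunter and Lichtenstein to be locally solvable for data in $C^{1,\beta}$ with $\beta>0$. The endpoint $C^1$ behaves differently. Misio{\l}ek and Yoneda \cite{MY} proved that the 2D equations are ill-posed in $C^1$. Bourgain and Li \cite{BL} and Elgindi and Masmoudi \cite{EM} showed that solutions can leave $C^1$ immediately; see also Jo and Kim \cite{JK}. More recently, Shikh Khalil \cite{SK} treated $B^1_{\infty,q}$ for $1<q<\infty$. Bang and Cheskidov \cite{BC1}, extending \cite{KJ}, found the sharp Lorentz range in which bounded axisymmetric vorticity can become unbounded at once.

In all of these results the norm that becomes large has the scaling of the Lipschitz norm. Losses of a definite fraction of a derivative are known for data below that scaling \cite{BT,JMO}. The finite time singularities of \cite{El,Sh,BC2} start from data that do have a classical solution for some time. To our knowledge it was not known whether $C^1$ data can fail to have a solution in, say, $C^{0.99}$. We show that in three dimensions they typically have none above the Onsager exponent $1/3$.

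Let $X$ be the closure of the divergence-free fields of class $C_c^\infty(\R^3)$ in the norm $\|u\|_{\infty}+\|\nabla u\|_\infty+\|u\|_{L^2}$. By a \emph{weak solution} we mean a distributional solution of \eqref{eq:E} in $L^\infty(0,T;L^2)$. It is \emph{admissible} if $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}$ for a.e.\ $t$. Our main result is the following.

\begin{theorem}\label{thm:1}
The data $u_0\in X$ with the following property form a residual subset of $X$. For every $T>0$ and every $\alpha>1/3$, problem \eqref{eq:E} has no weak solution in $L^3(0,T;C^\alpha)$ and no admissible solution in $L^1(0,T;C^\alpha)$. Some of these data are axisymmetric without swirl, are smooth away from the origin and have compactly supported vorticity.
\end{theorem}

The solutions that are excluded need not have any symmetry. The exponent $1/3$ is the natural limit for the first assertion: on $\mathbb T^3$, every $C^1$ datum has weak solutions in $C^\alpha$ for all $\alpha<1/3$, by a theorem of Khor, Miao and Ye \cite{KMY}. We do not prove the analogue of their theorem on $\R^3$. Their solutions gain energy, and we leave open whether admissible solutions can also be excluded for $0<\alpha\le1/3$; see Remark \ref{rem}.

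In the plane, $C^1$ data with compactly supported vorticity have a unique global solution \cite{Yu}, and its vorticity stays continuous. Writing this vorticity as a smooth function plus a uniformly small one shows that $u(t)$ has modulus of continuity $o(h\log\frac1h)$. Nothing more is true, which gives a sharp form of the theorem of \cite{MY}.

\begin{theorem}\label{thm:2}
Let $T,\varepsilon>0$ and $0<\Omega(h)=o(h\log\frac1h)$ as $h\to0$. There is a divergence-free $u_0\in C^1\cap L^2(\R^2)$ with compactly supported vorticity and $\|u_0\|_{C^1}<\varepsilon$ such that
$$
\lim_{h\to0^+}\frac{|u(t,he_1)-u(t,0)|}{\Omega(h)}=\infty\qquad\text{for every }0<t\le T .
$$
The flow map is not Lipschitz at any of these times.
\end{theorem}

To state the result behind Theorem \ref{thm:1} we pass to the vorticity. In cylindrical coordinates, an axisymmetric field without swirl is determined by the scalar $q=(\partial_ru_z-\partial_zu_r)/r$. We write $u=V[q]$, where
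\begin{equation}\label{eq:BS}
V_r=-r\psi_z,\qquad V_z=2\psi+r\psi_r,\qquad \psi_{rr}+\tfrac3r\psi_r+\psi_{zz}=q .
\end{equation}
Thus $\psi$ is a Newtonian potential in $\R^5$. The Euler equations say that $q$ is transported by $V[q]$. Put $[u]_\alpha=\sup_{0<|x-y|\le1}|u(x)-u(y)|/|x-y|^\alpha$.

\begin{theorem}\label{thm:3}
Let $U=V[q_0^0]$, with $q^0_0\in C_c^\infty(\R^3\setminus\{0\})$ axisymmetric and $\partial_zU_z(0)<0$. There is $T_0>0$ with the following property. For $0<T\le T_0$ and $1/3<\alpha<1$ there are $c>0$, $T'<T$ and smooth axisymmetric solutions $u_n$ without swirl on $[0,T]$ such that

1. $u_n(0)\to U$ in $X$, and $\operatorname{curl}(u_n(0)-U)$ is supported in $0<|x|\le e^{1-n}$;

2. $[u_n(t)]_\alpha\ge e^{cn}$ for $T'\le t\le T$ and all large $n$.
\end{theorem}

The field $U$ can be taken arbitrarily small. We add three perturbations to it, at successively smaller scales.
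\begin{itemize}
\item The first exerts almost no strain at $t=0$. The flow of $U$ destroys this cancellation, as in \cite{EM,JK}, and a large strain appears.
\item That strain draws in the second, a thin tube of vorticity along the axis. It settles into a nearly steady stream, an axisymmetric relative of the example of Bahouri and Chemin \cite{BaC}. The stream surrounds an irrotational ball of radius $e^{-5n}$ in which the strain is about $Ln$, with $L$ as large as we wish.
\item The third is a vortex ring of size roughly $\rho$ and circulation roughly $\rho^2$ inside this ball. It is stretched almost to unit radius and its core stays concentrated. The core then has radius about $\rho^{3/2}$ and velocity about $\rho^{1/2}$, which accounts for the exponent $1/3$.
\end{itemize}

Our decomposition of the velocity follows Kiselev and \v Sver\'ak \cite{KS}, Elgindi \cite{El} and Kim and Jeong \cite{KJ}. We study the core in Lundgren's variables \cite{Lu} by the moment method of \cite{Ma,ISG}; energy and corrected moments were also combined by Meyer \cite{Me}. Baire category arguments for the 2D equations appear in \cite{AS,BGZ}. To pass from Theorem \ref{thm:3} to Theorem \ref{thm:1} we use the relative energy inequality in the following form.

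\begin{theorem*}[Weak-strong stability; see {\cite[\S4.4]{Li}}]
Let $u$ be admissible on $[0,T]$. Let $w\in C^1([0,T];H^m)$, for all $m$, be divergence-free with $w_t+w\cdot\nabla w+\nabla\pi=f$. Then
$$
\|u-w\|_{L^\infty L^2}\le C\big(\|u_0-w(0)\|_{L^2}+\|f\|_{L^2L^2}\big),
$$
where $C$ depends only on $T$ and $\|\nabla w\|_\infty$.
\end{theorem*}

Section \ref{sec:2} contains the velocity estimates and the first two perturbations. Their evolution is described in Proposition \ref{prop}, which is proved in Section \ref{sec:3}. The last three sections prove Theorems \ref{thm:3}, \ref{thm:1} and \ref{thm:2}.

\section{Vorticity and the Lagrangian flow}\label{sec:2}

All functions on $\R^3$ in Sections \ref{sec:2}--\ref{sec:4} are axisymmetric. We use
$$
\sigma=-\log|x|,\qquad \sigma_*=-\tfrac13\log(r^2|z|),\qquad \theta=r/|z|,\qquad D=\operatorname{diag}(1,1,-2).
$$
The flow of $Dx$ preserves $\sigma_*$. Its particles arrive along the axis, turn at $\sigma\approx\sigma_*$ and leave along the plane $z=0$. Put $\tilde V[q]=V[q]-V[q](0)$ and define the \emph{strain}
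$$
s[q](\sigma)=\frac3{8\pi}\int_{|x|>e^{-\sigma}}\frac{r^2z}{|x|^5}\,q\,dx .
$$
Let $Q=c_0(r^2z)^{-1/3}$, which is odd in $z$. Then
$$
\partial_\sigma s[fQ]=\int f\,d\nu,\qquad d\nu=\tfrac32c_0\,\theta^{7/3}(1+\theta^2)^{-5/2}d\theta ,
$$
where $f$ is taken on the sphere $|x|=e^{-\sigma}$ and averaged over the two hemispheres. We choose $c_0$ so that $\nu$ is a probability measure. Note that $\nu(\theta>M)\le CM^{-5/3}$ and $\nu(\sigma_*-\sigma>d)\le Ce^{-5d}$.

\begin{lem}\label{lem:univ}
If $|q|\le m$ and $|\supp q|\le\ell^3$, then $|V_r[q]|\le Cm\ell r$ and $|V[q]|\le Cm\ell(r+\ell)$.
\end{lem}

\begin{proof}
Use the bound $|V_r|/r\le C|x|^{-2}*|q|$ of \cite{SY}. For the second estimate use the Biot--Savart law together with $r(y)\le r(x)+|x-y|$.
\end{proof}

Let $\cA_j=\{j\le\sigma<j+1\}$ and $q_j(x)=e^{-j}q(e^{-j}x)$. Define
$$
\|q\|_j=\sup_{\cA_0\cap\{\theta\le1\}}r^{3/4}|q_j|+\|q_j\|_{L^{5/2}(\cA_0)} .
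$$
The norm $\|Q\|_j$ is finite and independent of $j$. The rate of change of $\log(r^2|z|)$ along $\tilde V[q]$ is
$$
\cL[q]=2V_r[q]/r+\tilde V_z[q]/z .
$$

\begin{lem}\label{lem:key}
If $q$ is supported in $\cA_j$, then $s=s[q](\sigma(x))$ satisfies $|s|\le C\|q\|_j$ and
\begin{equation}\label{eq:key}
\frac{|\tilde V[q]-sDx|}{|x|}+\Big|\frac{V_r[q]}r-s\Big|+\frac{|\cL[q]|}{1+\theta}\le Ce^{-|j-\sigma|}\|q\|_j .
\end{equation}
For $\sigma\ge j+2$ the same bound holds for $|\nabla\tilde V[q]-sD|$. The function $\cL[Q]$, defined by summing over $j$, depends only on $\theta$ and tends to $-2$ as $\theta\to0$.
\end{lem}

\begin{proof}
By scaling take $j=0$. The part of $q$ in $\theta\le1$ lies in $L^k(\R^5)$ for $5<k<16/3$. The rest is supported away from the axis, where the kernel of $\nabla\psi$ with respect to $dr\,dz$ is bounded by the inverse distance, and $5/2>2$. Hence $\psi\in C^1$ with norm at most $C\|q\|_0$.

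Outside $\cA_0$ the potential is harmonic, and $|\psi|+|x||\nabla\psi|\le C\|q\|_0|x|^{-3}$. Moreover $\psi_z(0)=-s[q](\infty)$. Now \eqref{eq:BS} and Taylor's formula at the origin give all the estimates.

The series for $\cL[Q]$ converges uniformly on compact subsets of $\{z\ne0\}$. Its sum is therefore continuous, and it is even in $z$ and invariant under dilations. Let $f_R(z)=\tilde V_z[Q1_{|x|<R}](ze_3)/z$. On the axis, incompressibility gives $\cL[Q1_{|x|<R}]=-zf_R'(z)$. By scaling,
$$
\int_{1/e}^1\cL[Q1_{|x|<R}](ze_3)\frac{dz}z=f_R(1/e)-f_R(1)=f_{eR}(1)-f_R(1).
$$
The right side tends to $-2$ as $R\to\infty$, by \eqref{eq:key} and because $\nu$ has mass one.
\end{proof}

It will be convenient to prescribe the ring at a positive time.

\begin{lem}\label{lem:two}
Let $f,g\in C_c^\infty(\R^3)$ and $t_0\in[0,T]$. There are smooth compactly supported functions $q,p$ on $[0,T]\times\R^3$, transported by
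\begin{equation}\label{eq:v}
v=\tilde V[q]+V[p],
\end{equation}
such that $q(0)=f$ and $p(t_0)=g$. If $\dot Z=V[q](0)$ and $Z(0)=0$, then $u(t,x)=V[q+p](t,x-Z(t))$ solves the Euler equations.
\end{lem}

\begin{proof}
Consider the convex set of continuous, divergence-free, axisymmetric fields $v$ without swirl such that $|v|\le C(1+r)$ and the spatial log-Lipschitz constant is at most $C'$. Transport $f$ from time $0$ and $g$ from time $t_0$ by $v$, and form the right side of \eqref{eq:v}.

By Lemma \ref{lem:univ} the new field obeys the first bound, with $C$ depending only on $f$ and $g$. The supports stay in a ball determined by $C$. So the vorticity is bounded, and the second bound holds for a suitable $C'$. The map is continuous for locally uniform convergence, and its image is equicontinuous in $(t,x)$. Schauder's theorem gives a fixed point.

Its flow is H\"older continuous, hence so are $q$ and $p$. Then $v$ is $C^{1,\beta}$ in space, and smoothness follows by iteration. The last claim is a change of frame.
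\end{proof}

We now define the data. After rescaling time we may assume that $s[q^0_0](\infty)=-\frac12\partial_zU_z(0)=3$. Fix $L\ge1$ and the following smooth functions.
\begin{itemize}
\item $\chi$ is nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.
\item $b(\theta)$ is nonincreasing and nonconstant, is constant near $0$ and near $\infty$, and has $\int b\,d\nu=0$.
\item $S$ is nondecreasing, vanishes exactly on $(-\infty,3]$, and equals $L$ on $[4,\infty)$.
\item $g\ge0$ has compact support in $(0,\infty)$, and $g(y)=y^{1/3}$ on $[1,e^{2\|S'\|_\infty}]$.
\end{itemize}
There is $c_1>0$ such that
\begin{equation}\label{eq:b}
\int b(e^{-3t}\theta)\,d\nu\ge4c_1t\qquad(0\le t\le1).
\end{equation}
Put $a(\xi,\zeta)=S'(\zeta)\,g\big(S(\zeta)/S(\xi)\big)$ for $\xi>3$, and $a=0$ otherwise. Since $S\ge0$ and $S''$ is bounded, $S'^2\le CS$. It follows that $a$ is Lipschitz. With $\kappa=n^{-1/5}$ we set
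\begin{align*}
q^1_0&=\kappa\,Q\,b(\theta)\,\chi\big(\log(\theta/\sqrt n)\big)\,\chi(n-\sigma)\,\chi(\sigma_*-2n),\\
q^2_0&=Q\,a(\sigma/n,\sigma_*/n)\,\chi(\log(n\theta)).
\end{align*}
For large $n$ both are smooth and compactly supported away from the axis. (For $q^2_0$, note that $\sigma_*\ge\sigma+1$ where the last factor is nonzero.)

\begin{lem}\label{lem:data}
As $n\to\infty$, $V[q_0^1+q_0^2]\to0$ in $X$ and $s[q_0^1+q_0^2]\to0$ uniformly.
\end{lem}

\begin{proof}
Cut $q^1_0+q^2_0$ into pieces $f_j$ by a smooth partition of unity in $\sigma$, and rescale them to the unit annulus. The vorticity $\omega$ of a piece of $q_0^1$ satisfies $|\omega|+\min(r,|z|)|\nabla\omega|\le C\kappa\theta^{1/3}$ and is supported in $\theta\le e\sqrt n$. For $q_0^2$ the same holds without $\kappa$, with support in $\theta\le e/n$. In both cases $\|\omega\|_{C^{1/30}}\le Cn^{-1/60}$. With $s_j=s[f_j](\infty)$, Schauder estimates give
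$$
|\nabla V[f_j]-s_jD1_{|x|<1}|\le Cn^{-1/60}\min(|x|,|x|^{-3}).
$$
After scaling back these errors are summable. Since $\int b\,d\nu=0$, only the cutoffs contribute to the strain of $q^1_0$. Hence
$$
\sum_j|s_j|\le C(n\kappa n^{-5/6}+\kappa+n\cdot n^{-10/3})\le Cn^{-1/30},
$$
and the same bound holds for $s[q_0^1+q_0^2]$. So $\nabla V\to0$ uniformly. The $L^\infty$ and $L^2$ norms of $V$ tend to zero because the vorticity is bounded and supported in $|x|\le e^{1-n}$.
\end{proof}

\begin{prop}\label{prop}
There is $T_0\in(0,1]$, depending only on $U$, with the following property. Let $T\le T_0$, and let $q,p$ be as in Lemma \ref{lem:two} with $q(0)=q_0^0+q_0^1+q_0^2$. Suppose that
$$
|p|\le m,\qquad|\supp p(t)|\le\ell^3,\qquad\ell\le e^{-6n},\qquad m\ell\le\kappa .
$$
Then for large $n$ the function $q(t)$ vanishes in the ball $|x|\le e^{-5n}$, and there
$$
\tilde V[q]=s(t)Dx+\mathcal R,\qquad\mathcal R(t,0)=0,\qquad|\nabla\mathcal R|\le e^{-n/2}.
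$$
Moreover $1\le s(t)\le Cn$ on $[0,T]$, and $s(t)/n\to L$ uniformly on $[n^{-1/4},T]$.
\end{prop}

\section{Proof of Proposition \ref{prop}}\label{sec:3}

Write $q=q^0+q^1+q^2$ for the transported pieces and $s(t,\sigma)=s[q(t)](\sigma)$. We shall choose a large constant $A$, then a large $M$, and then let $n\to\infty$. Constants $C$ may depend on $U$, $L$ and $A$, but not on $M$ or $n$. The symbol $o(1)$ refers to $n\to\infty$ with $M$ fixed.

We argue by continuity. Assume that on some interval $[0,t^*]$
\begin{gather}
\supp q^1\subset\{\tfrac34n\le\sigma\le\tfrac94n\},\qquad\supp q^2\subset\{\tfrac{11}4n\le\sigma\le\tfrac{17}4n\},\label{H1}\\
\|q^1\|_j\le A\kappa,\qquad\|q^2\|_j\le A\qquad\text{for all }j,\label{H2}\\
s\ge1\ \text{ for }\sigma\ge\tfrac12n,\qquad s\ge1+c_1\kappa nt\ \text{ for }\sigma\ge\tfrac52n.\label{H3}
\end{gather}
These hold with room to spare at $t=0$, by Lemma \ref{lem:data}. We shall improve each of them.

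On compact sets away from the origin, $v=\tilde V[q^0]+o(1)$. By Lemma \ref{lem:univ} we can therefore fix $T_0$, depending only on $U$, so that $q^0(t)$ stays in a fixed compact subset of $\R^3\setminus\{0\}$ and $2\le s[q^0(t)](\infty)\le4$.

Put $\gamma=\kappa$ in the region $\frac12n\le\sigma\le\frac52n$, and $\gamma=1$ in the region $\frac52n<\sigma\le6n$. Let $w=1/\theta$. By Lemmas \ref{lem:univ} and \ref{lem:key}, trajectories in these regions satisfy $|\dot\sigma|\le2s+C$ and
\begin{equation}\label{eq:ode}
\begin{gathered}
\tfrac d{dt}\log r=s+O(\gamma),\qquad\dot w=-3sw+O(\gamma(1+w)),\\
\dot\sigma_*=O(\gamma(1+\theta)).
\end{gathered}
\end{equation}
Also $s\le C\kappa n$ for $\sigma\le\frac{11}4n$. As long as $w\le1$, it can increase by at most $C\kappa$ in the first region. In the second region, \eqref{H3} shows that up to time $t$ it can increase by at most
\begin{equation}\label{eq:beta}
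C\int_0^te^{-\frac32c_1\kappa n(t^2-\tau^2)}d\tau\le\beta(t):=C\min\big(t,(\kappa n)^{-1/2}\big).
\end{equation}

\subsection*{Step 1: supports and outgoing vorticity}
Follow a particle of $q^1$ or $q^2$, and let $\zeta_0$ be its initial value of $\sigma_*$. Until the first time at which $\theta\ge1$ we have $\sigma_*=\zeta_0+O(1)$. From then on $w\le C$ and $\log r\ge-\zeta_0-C$, by \eqref{eq:ode} and $s\ge0$. In both phases
\begin{equation}\label{eq:trop}
\sigma=\min(-\log r,\;3\zeta_0+2\log r)+O(1)\le\zeta_0+C .
\end{equation}
The outermost particle of $q^1$ feels a strain of at most $4$, and that of $q^2$ a strain of at most $C\kappa n$. Hence
$$
\supp q^1\subset\{n-C\le\sigma\le2n+C\},\qquad\supp q^2\subset\{3n-o(n)\le\sigma\le4n+C\},
$$
which improves \eqref{H1}. A particle with $\theta\le1$ had $\theta\le2$ at all earlier times. Therefore
\begin{equation}\label{eq:in}
|q^i|\le C\gamma|Q|\quad\text{where }\theta\le1\qquad(i=1,2).
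\end{equation}

In the region $\theta\ge1$ we only control the distribution function. Take two particles of $q^i$ with $\zeta_0\in[k,k+1)$, and let $\Delta$ be the difference of their values of $\log r$. We have $|s(\sigma)-s(\sigma')|\le C\gamma(1+|\sigma-\sigma'|)$, so \eqref{eq:ode} and \eqref{eq:trop} give $|\dot\Delta|\le C(1+|\Delta|)$. If both particles lie in $\cA_j\cap\{\theta\ge1\}$ at time $t$, it follows that $|\Delta(0)|\le C$.

All such particles thus start in a set on which $r^2|z|\le e^{-3k}$ and $\log r$ ranges over an interval of length $C$. This set has volume at most $Ce^{-3k}$, and the particles carry $|q^i|\le C\gamma e^k$. Summing over $k$ gives
$$
\big|\{x\in\cA_j:\ \theta\ge1,\ |q^i|>\lambda\}\big|\le C(\gamma/\lambda)^3 .
$$
The set $\cA_0\cap\{\theta\ge\Theta\}$ has measure $O(1/\Theta)$. Hence for every $\Theta\ge1$
\begin{equation}\label{eq:tail}
\|q^i1_{\theta\ge\Theta}\|_j\le C\gamma\Theta^{-1/15},\qquad\int_{\cA_j\cap\{\theta\ge\Theta\}}\frac{r^2|z|}{|x|^5}|q^i|\,dx\le C\gamma\Theta^{-5/3}.
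\end{equation}
For $i=1$ the errors in \eqref{eq:ode} are of size $A\kappa=o(1)$. So the constants in \eqref{eq:in} and \eqref{eq:tail} do not depend on $A$ in this case. This improves the first bound in \eqref{H2}.

\subsection*{Step 2: the strain of $q^1$}
Let $0<t\le t^*$ and $\Theta=c/(\kappa t)$ with $c$ small. Take a point $x$ with $n+C\le\sigma\le2n$ and $\theta\le\Theta$, and follow it back to its initial position $x_0$. The path stays in the first region. Since $\dot\sigma\le C+C\kappa(\sigma-n)_+$, we have $\sigma(x_0)\ge n$.

By \eqref{eq:ode} and \eqref{H3}, $\frac d{dt}\log\theta\ge3-C\kappa(1+\theta)$. Thus the angle never exceeds $2\theta(x)$ along the path. Writing $\theta=\theta(x)$, we get
$$
\log\theta(x_0)\le\log\theta-3t+C\kappa t(1+\theta),\qquad\frac{Q(x_0)}{Q(x)}=1+O(\kappa t(1+\theta)).
$$
The cutoff at $\theta\sim\sqrt n$ acts where $b<0$, so it only increases $b$. If $\sigma_*(x)\le2n-1$, the monotonicity of $b$ now gives
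$$
\frac{q^1(t,x)}{\kappa Q(x)}\ge b(e^{-3t}\theta)-C\kappa t(1+\theta).
$$
We integrate this against $\nu$, using \eqref{eq:b} and $\int\theta\,d\nu<\infty$. The points with $\theta\le\Theta$ and $\sigma_*>2n-1$ have $|q^1|\le C\kappa|Q|$, so they contribute $O(\kappa)$ to the strain in total. So do the $O(1)$ shells at the two ends of the support. By \eqref{eq:tail}, the region $\theta\ge\Theta$ contributes $O(\kappa(\kappa t)^{5/3})$ per shell. Therefore
\begin{equation}\label{eq:s1}
s[q^1(t)](\sigma)\ge2c_1\kappa t\,(\min(\sigma,2n)-n)_+-C\kappa .
\end{equation}

\subsection*{Step 3: the sign of $q^2$}
Initially $zq^2\ge0$. A particle that has crossed the plane $z=0$ satisfies $w\le\beta(t)$, by \eqref{eq:beta}. So \eqref{eq:tail} gives
$$
s[q^2(t)](\sigma)\ge-Cn\beta(t)^{5/3}\ge-Cnt(\kappa n)^{-1/3}=-o(1)\,\kappa nt ,
$$
where we used $\kappa^4n\to\infty$. This term is present only for $\sigma\ge\frac{11}4n$. Together with \eqref{eq:s1} and $s[q^0]\ge2$, it improves \eqref{H3}.

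\subsection*{Step 4: the profile of $q^2$}
Define
$$
E(t)=\sup\big\{|q^2/Q-S'(\sigma/n)|:\ M^{-1}\le\theta\le M\big\}.
$$
Below, $\epsilon_M$ denotes quantities independent of $n$ that tend to $0$ as $M\to\infty$. By \eqref{eq:in} and \eqref{eq:tail}, for $\frac52n\le\sigma\le6n$ we have
$$
\sum_je^{-|j-\sigma|}\|q-S'(\sigma/n)Q\|_j\le CE+\epsilon_M+o(1).
$$
Lemma \ref{lem:key} and the definition of $\nu$ then give
\begin{align}
s(t,\sigma)/n&=S(\sigma/n)+O(E+\epsilon_M)+o(1),\label{eq:S}\\
\cL[q]&=-2S'(\sigma/n)+O(E+\epsilon_M)+o(1)\qquad\text{where }\theta\le M^{-1}.\label{eq:L}
\end{align}

Take $x$ at time $t$ with $\theta\le M$ and $\frac{11}4n\le\sigma\le\frac{17}4n$. (For other $\sigma$ both $q^2$ and $S'$ vanish.) Follow it back to $x_0$. The path stays in the second region: indeed $|\dot\sigma|\le C\kappa n$ for $\sigma\le\frac{11}4n$, while $\theta\le2M$ by \eqref{eq:beta}, and so $\frac d{dt}\log|z|\le CM$. In particular $E(t)$ is bounded by a constant depending on $M$. Furthermore
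$$
\tfrac d{d\tau}\log\theta\ge3c_1\kappa n\tau-CM .
$$
Hence the path spends only a time $o(1)$ in $\{\theta\ge M^{-1}\}$, and $\theta(x_0)\le1/n$ if $t\ge n^{-1/4}$.

Put $I(t)=\int_0^tE+\epsilon_M+o(1)$ and $\zeta=\sigma(x)/n$. Let $\Xi$ solve $\dot\Xi=2S(\Xi)$ with $\Xi(t)=\zeta$. Along the path $\sigma=-\log|z|+O(\log M)$. So \eqref{eq:S} and Gronwall's inequality give $\sigma/n=\Xi+O(I(t))$. By \eqref{eq:L},
\begin{equation}\label{eq:amp}
\frac{q^2(t,x)}{Q(x)}=\frac{q^2_0(x_0)}{Q(x_0)}\exp\Big(-\frac23\int_0^tS'(\Xi)\,d\tau+O(I(t))\Big).
\end{equation}
The exponent is also bounded independently of $M$, by \eqref{eq:ode}.

Suppose in addition that $\theta(x)\ge M^{-1}$ and $t\ge n^{-1/4}$. Then $\sigma_*(x_0)/n=\zeta+o(1)$, and the first factor in \eqref{eq:amp} equals $a(\Xi(0),\zeta)+O(I(t))$. For $\zeta>3$ we have $S(\zeta)/S(\Xi(0))=\exp(2\int_0^tS'(\Xi))$. The definition of $a$ therefore gives, for every $\zeta$,
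$$
a(\Xi(0),\zeta)\exp\Big(-\frac23\int_0^tS'(\Xi)\Big)=S'(\zeta).
$$
We conclude that $E(t)\le CI(t)$ for $t\ge n^{-1/4}$. Since $\int_0^{n^{-1/4}}E=o(1)$, Gronwall's inequality yields
$$
E\le\epsilon_M+o(1)\ \text{ on }[n^{-1/4},t^*],\qquad I\le\epsilon_M+o(1)\ \text{ on }[0,t^*].
$$
For large $M$, \eqref{eq:amp} now gives $|q^2|\le2\|a\|_\infty|Q|$ where $\theta\le M$. With \eqref{eq:tail} we obtain $\|q^2\|_j\le2\|a\|_\infty\|Q\|_0+1$. This bound does not involve $A$, so it improves \eqref{H2} if $A$ was chosen large enough.

Hence \eqref{H1}--\eqref{H3} hold on $[0,T]$. Put $s(t)=s(t,5n)$. Since $M$ can be taken arbitrarily large, \eqref{eq:S} shows that $s(t)/n\to L$. The bound on $\mathcal R$ follows from Lemma \ref{lem:key} and \eqref{H1}.\qed

\section{Proof of Theorem \ref{thm:3}}\label{sec:4}

We first show that a planar vortex stays concentrated in a strain that decays like $1/\tau$. Let $K(y)=y^\perp/|y|^2$, where $y^\perp=(-y_2,y_1)$.

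\begin{lem}\label{lem:conf}
For $0<\epsilon\le1/20$ there are $\delta,\tau_0,C_\epsilon>0$ with the following property. Let $\mu_\tau$, $\tau_0\le\tau\le\tau_1$, be probability measures on $\R^2$ with densities at most $2$, supported in the unit disc at $\tau=\tau_0$ and transported by
\begin{equation}\label{eq:y}
\frac{dy}{d\tau}=K*\mu_\tau+\frac3{2\tau}(y_1,-y_2)+\frac1\tau B(\tau,y)+f(\tau,y).
\end{equation}
Assume that on $\supp\mu_\tau$ the field $B$ is $\delta$-Lipschitz and $|f|\le\tau^{-5/4}$. Then the standard deviation of $\mu_\tau$ is at most $C_\epsilon\tau^\epsilon$.
\end{lem}

\begin{proof}
Move the origin to the center of mass, and let $m_k=(\int|y|^kd\mu)^{1/k}$. The bound on the density gives $m_k\ge c>0$. Equation \eqref{eq:y} keeps its form, now with $|B|\le\delta(|y|+m_1)$ and $|f|\le2\tau^{-5/4}$. Its first two terms equal $\nabla^\perp\Psi*\mu$, where
$$
\Psi(y)=\log|y|-\frac3{2\tau}y_1y_2 .
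$$
We assume that $\supp\mu_\tau\subset\{|y|\le\tau^{2/5}\}$ and improve this by a factor of two. The constants below do not depend on $\tau_0$ or $\delta$.

\emph{Energy.} The field $\nabla^\perp\Psi*\mu$ does not contribute to the derivative of $\iint\Psi(y-y')\,d\mu\,d\mu$. We have $|\nabla\Psi(y-y')|\le2/|y-y'|$ and $|\partial_\tau\Psi|\le C\tau^{-6/5}$. So the derivative is at most $2\delta/\tau+C\tau^{-6/5}$, and
$$
\iint\log_+|y-y'|\,d\mu\,d\mu\le C+2\delta\log\tau .
$$
For $0<\eta<1$, the pairs with $|y-y'|>e^{C/\eta}\tau^{2\delta/\eta}$ thus have measure at most $\eta$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:m1}
m_1\le\iint|y-y'|\,d\mu\,d\mu\le e^{C/\eta}\tau^{2\delta/\eta}+\sqrt{2\eta}\,m_2 .
\end{equation}

\emph{Moments.} For $k\in\{2,60\}$ put
$$
P_0=|y|^k,\qquad P_1=-\frac{3k}{2\tau}|y|^ky_1y_2,\qquad N_k=\Big(\int(P_0+P_1)\,d\mu\Big)^{1/k}.
$$
Then $N_k$ is comparable to $m_k$. For a homogeneous polynomial $P$ of degree $d$ we have
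$$
\int\nabla P\cdot K*\mu\,d\mu=\frac12\iint H_P\,d\mu\,d\mu,\qquad H_P(y,y')=(\nabla P(y)-\nabla P(y'))\cdot K(y-y').
$$
If $d\ge4$, then
$$
|H_P(y,y')-H_P(y,0)-H_P(y',0)|\le C\big(|y|^{d-3}|y'|+|y'|^{d-3}|y|\big).
$$
Indeed, this is the mean value theorem when $|y'|\le|y|/2$ or vice versa, and otherwise each term is $O(|y|^{d-2})$.

Now $H_{P_0}(y,0)=0$, and $H_{P_0}\equiv0$ when $k=2$. The corrector $P_1$ was chosen so that
$$
H_{P_1}(y,0)+\frac3{2\tau}\nabla P_0\cdot(y_1,-y_2)=0 .
$$
The terms coming from $\partial_\tau P_1$, from the strain acting on $P_1$, and from $f$ are $O(\tau^{-6/5}m_k^k)$. The term coming from $B$ is $O(\delta m_k^k/\tau)$. Altogether
$$
\frac{dN_k}{d\tau}\le C\Big(1_{k>2}\frac{m_1}{N_k^2}+\frac{m_1}\tau+(\delta+\tau_0^{-1/5})\frac{N_k}\tau\Big).
$$
Take $k=2$ and insert \eqref{eq:m1}. Choose $\eta$ small, then $\delta$ small and $\tau_0$ large. We get $dN_2/d\tau\le\epsilon N_2/(2\tau)+C_\epsilon\tau^{\epsilon-1}$, and hence
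\begin{equation}\label{eq:m2}
m_1\le m_2\le C_\epsilon\tau^\epsilon .
\end{equation}
For $k=60$ we then have
$$
dN_k/d\tau\le C_\epsilon\tau^\epsilon N_k^{-2}+C_\epsilon\tau^{\epsilon-1}+N_k/(4\tau).
$$
A large multiple of $\tau^{7/20}$ is a supersolution, so $m_{60}\le C_\epsilon\tau^{7/20}$.

\emph{Support.} The mass outside $|y|\le\tau^{2/5}/8$ is therefore at most $C_\epsilon\tau^{-3}$, and the velocity it induces is at most $C_\epsilon\tau^{-3/2}$. For a particle with $\frac14\tau^{2/5}\le|y|\le\tau^{2/5}$ this gives
$$
|K*\mu-K(y)|\le Cm_1|y|^{-2}+C_\epsilon\tau^{-3/2}.
$$
Consequently, if $\delta$ is small and $\tau_0$ is large,
$$
\frac d{d\tau}\Psi(y(\tau))\le\frac{4\delta}\tau+C_\epsilon\tau^{\epsilon-6/5}\le\frac2{5\tau}.
$$
Since $\Psi=\log|y|+O(\tau^{-1/5})$, no particle can pass from $|y|=\frac14\tau^{2/5}$ to $|y|=\frac12\tau^{2/5}$. This closes the continuity argument, and \eqref{eq:m2} is the claim.
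\end{proof}

We turn to the theorem. Since $\alpha>1/3$, we can choose $\epsilon\le1/20$ and then $N\ge4$ such that
\begin{equation}\label{eq:N}
(1+\alpha)(\tfrac12-\epsilon)(N-3)>(1-\alpha)(N+7).
\end{equation}
Take $\tau_0$ from Lemma \ref{lem:conf}, and set
\begin{gather*}
L=N/T,\qquad t_0=1/L,\qquad R_0=e^{-(N+6)n},\\
d_0=e^{-n}R_0,\qquad\Gamma=2\pi\tau_0Ln\,d_0^2 .
\end{gather*}
Let $0\le\varphi\le1$ be smooth, supported in the unit disc, with integral one. Apply Lemma \ref{lem:two} with $q(0)$ as in Proposition \ref{prop} and
$$
r\,p(t_0)=\frac\Gamma{d_0^2}\,\varphi\Big(\frac{r-R_0}{d_0},\frac z{d_0}\Big).
$$
Call the resulting solution $u_n$. We may take $m=Cn/R_0$ and $\ell=Ce^{-2n/3}R_0$. Then $m\ell\le Cne^{-2n/3}$, and Proposition \ref{prop} applies. Put
$$
\phi(t)=\int_{t_0}^ts=Ln(t-t_0)+o(n),\qquad R=R_0e^\phi,\qquad d=d_0e^{-\phi/2}.
$$
In the ball $|x|\le e^{-5n}$, Lemma \ref{lem:univ} gives
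$$
\tfrac d{dt}\log r=s+O(e^{-n/2}),\qquad\dot z=-2sz+O\big(e^{-n/2}(|x|+\ell)\big).
$$
Hence on $\supp p$ we have $r=R(1+O(e^{-n/2}))$. We also have $|z|\le e^{3n}R_0$ for $t\le t_0$, and $|z|\le Ce^{-n/2}R$ for $t\ge t_0$. As $R(T)=e^{-7n+o(n)}$, the ring never leaves this ball.

\subsection*{The initial data}
The vorticity of $V[p]$ has maximum comparable to $ne^\phi$. Let $G=n+\log(2+\|\nabla p\|_\infty)$, so that $G(t_0)\le Cn$. The usual logarithmic inequality gives $\|\nabla V[p]\|_\infty\le Cne^\phi G$ on $[0,t_0]$. The transport equation then gives
$$
|\dot G|\le Cn+Cne^\phi G .
$$
Since $\int_0^{t_0}ne^\phi\,dt\le C$, we obtain $G(0)\le Cn$. Thus
$$
\|\nabla V[p(0)]\|_\infty\le Cn^2e^{-n+o(n)},
$$
and $V[p(0)]\to0$ in $X$. Together with Lemma \ref{lem:data} this proves assertion 1.

\subsection*{The core}
For $t\ge t_0$ introduce
$$
y=\frac{(r-R,z)}d,\qquad\tau=\tau_0+\int_{t_0}^t\frac\Gamma{2\pi d^2}\,dt' .
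$$
We have $\Gamma/(2\pi d^2)=\tau_0Ln\,e^\phi$ and $\dot\phi=Ln(1+o(1))$. Therefore
$$
\tau=\tau_0e^\phi(1+o(1)),\qquad s\,\frac{dt}{d\tau}=\frac{1+o(1)}\tau .
$$
Let $\mu_\tau$ be the probability measure $\Gamma^{-1}rp\,dr\,dz$, written in the variable $y$. It is transported by the flow, and its density is at most $2$.

For points $\xi,\xi'$ of the meridian half-plane within $R/4$ of $(R,0)$, the axisymmetric Biot--Savart kernel with respect to $r'p\,d\xi'$ is
$$
\frac1{2\pi}K(\xi-\xi')+O\Big(\frac1R\log\frac R{|\xi-\xi'|}\Big);
$$
see \cite{BCM}. It follows that $y$ obeys \eqref{eq:y}. The field $B$ collects $\mathcal R$ and the $o(1)$ error in the strain, so its Lipschitz constant is $o(1)$. The field $f$ comes from the error in the kernel. Since $d/R=e^{-n-3\phi/2}$, for large $n$
$$
|f|\le C\frac dR\log\frac Rd\le\tau^{-5/4}.
$$

By Lemma \ref{lem:conf} and Chebyshev's inequality, some meridian disc of radius $\varrho=2C_\epsilon\tau^\epsilon d$ carries three quarters of the mass of $\mu_\tau$. We have $p\ge0$, and $q$ vanishes on this disc. So the circulation around its boundary is at least $\frac34\Gamma$, and
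$$
\tfrac34\Gamma\le2\pi\varrho^{1+\alpha}[u_n(t)]_\alpha .
$$
For $t\ge T'=T-1/L$ we have $\phi\ge(N-2)n-o(n)$, so $\varrho\le d_0e^{-(\frac12-\epsilon)(N-3)n}$. Since $\Gamma\ge d_0^2$ and $d_0=e^{-(N+7)n}$, inequality \eqref{eq:N} gives assertion 2.\qed

\begin{remark}\label{rem}
The restriction $\alpha>1/3$ comes only from the ring. With one more dimension there is norm inflation in $C^\alpha$ for every $\alpha>0$. Take $p=0$, and add to $u_n$ a fourth component which is transported by $u_n$ and initially equals $e^{-n}z\chi(|x|-1)$. This gives a solution on $\R^3\times\mathbb T$. The axis points $z=\pm e^{-6n}$ end at a distance $e^{-(6+2LT)n+o(n)}$ from each other. So the $C^\alpha$ norm at time $T$ exceeds $e^{(2\alpha LT-7)n-o(n)}$, and $L$ is arbitrary. We do not know whether Theorem \ref{thm:3} holds for $\alpha\le1/3$.
\end{remark}

\section{Proof of Theorem \ref{thm:1}}

A weak solution in $L^3(0,T;C^\alpha)$ with $\alpha>1/3$ satisfies the local energy identity from time $0$ on, by the commutator estimate of \cite{CET}; see also \cite{DR}. Since $u\in L^3_{t,x}$ and $\pi\in L^{3/2}_{t,x}$, the spatial cutoff can be removed, and $u$ is admissible. It therefore suffices to consider admissible solutions.

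For $k\ge2$ let $\alpha_k=\frac13+\frac1k$. Let $F_k\subset X$ be the set of data that have an admissible solution on $[0,1/k]$ with $\int_0^{1/k}[u]_{\alpha_k}dt\le k$. Every datum that fails the conclusion of the theorem lies in some $F_k$. We show that $F_k$ is nowhere dense.

Suppose that $F_k$ is dense in a ball. We may center the ball at a field $W_0\in C_c^\infty$, and we call its radius $\varepsilon$. Let $W$ be the local smooth solution with datum $W_0$. Apply Theorem \ref{thm:3} with a small $U$ and a small $T\le1/k$. It provides a smooth solution $v$ with
$$
\|v(0)\|_X<\varepsilon,\qquad\int_0^T[v]_{\alpha_k}dt>k .
$$
Let $|x_j|\to\infty$ and $w_j=W+v(\cdot-x_j)$. These fields have uniformly bounded gradients, and they solve the Euler equations up to errors that tend to $0$ in $L^2L^2$.

Choose data in $F_k$ within $1/j$ of $w_j(0)$, with corresponding admissible solutions $u^j$. By weak-strong stability, $u^j-w_j\to0$ in $L^\infty L^2$. Hence $u^j(\cdot+x_j)\to v$ in $L^\infty L^2_{\rm loc}$. Lower semicontinuity and Fatou's lemma give $\int_0^T[v]_{\alpha_k}dt\le k$, a contradiction.

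For the last assertion, let $Y_0$ consist of the fields $V[q]$ with $q\in C_c^\infty(\{0<|x|<1\})$ axisymmetric. Let $Y$ be its closure in the Fr\'echet space $X\cap C^\infty(\R^3\setminus\{0\})$. If $U\in Y_0$ and $\partial_zU_z(0)<0$, then the data $u_n(0)$ of Theorem \ref{thm:3} lie in $Y_0$ and converge to $U$ in $Y$. The argument just given, with $w_j=u_n$ for a fixed large $n$, shows that $u_n(0)$ is not in the closure of $F_k$. So each $F_k$ is nowhere dense in the nonempty open set $\{u\in Y:\partial_zu_z(0)<0\}$. Baire's theorem completes the proof.\qed

\section{Proof of Theorem \ref{thm:2}}

This is a simpler version of Step 2 of Section \ref{sec:3}. By the scaling $u\mapsto\lambda u(\lambda t,x)$, it suffices to find one datum and one $T>0$. We may assume that $\Omega(h)\ge h$.

We use vorticities $\omega=\partial_1u_2-\partial_2u_1$ that are odd in both variables, and we work in the first quadrant. With $\sigma=-\log|x|$, put
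$$
s[\omega](\sigma)=\frac4\pi\int_{y_1,y_2>0,\ |y|>e^{-\sigma}}\frac{y_1y_2}{|y|^4}\,\omega\,dy .
$$
Expanding the Biot--Savart kernel as in Lemma \ref{lem:key} (compare \cite{KS}) gives
$$
|u(x)-s(\sigma)(x_1,-x_2)|\le C\|\omega\|_\infty|x| .
$$

Let $\kappa$ be small and $\sigma_0=1/\kappa$. Choose a smooth function $0\le k\le\kappa$ that vanishes for $\sigma\le\sigma_0$ and tends to zero at infinity. We require that $-k/\sigma\le k'\le0$ for $\sigma\ge\sigma_0+1$, and that the decay is so slow that
$$
k(\log\tfrac1h)\,h\log\tfrac1h\,\big/\,\Omega(h)\to\infty\qquad(h\to0).
$$
Let $\rho$ be smooth, with $0\le\rho\le1$, $\rho=0$ on $[0,\frac12]$ and $\rho=1$ on $[1,\infty)$. Let $\omega^0$ be smooth and compactly supported away from the origin, with $s[\omega^0](\infty)=3$. Set
$$
\omega_0=\omega^0+k(\sigma)\,\beta\,\rho(x_1/x_2^3)\,\rho(x_2/x_1^3),\qquad\beta=\frac{x_2^2-x_1^2}{|x|^2}.
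$$

We check that $u_0\in C^1$. Cut the second term into smooth pieces $f_j$ at $\sigma\approx j$, and rescale them to the unit annulus. An angular partition of unity writes $f_j=f'+f''$, where $f'$, $\partial_2f'$, $f''$ and $\partial_1f''$ are all $O(k(j))$ for large $j$. Then $\nabla\partial_2\Delta^{-1}f'$ is $O(k(j))$, and so is $\partial_1^2\Delta^{-1}f'=f'-\partial_2^2\Delta^{-1}f'$. The same applies to $f''$. Since $\int_0^{\pi/2}\beta\,x_1x_2\,d\vartheta=0$ on circles, the total strain of $f_j$ is $O(e^{-4j})$. As in Lemma \ref{lem:data}, the series of velocities converges in $C^1$.

Choose $T\le1$, depending only on $\omega^0$, so that the transported $\omega^0$ stays away from the origin and has strain in $[2,4]$. For $\sigma\ge\sigma_0/2$ we then have
\begin{gather*}
u=s\,(x_1,-x_2)+O(\kappa|x|),\qquad|\partial_\sigma s|\le C\kappa,\\
|\dot\sigma|\le C\kappa\sigma,\qquad\dot\beta=-2s(1-\beta^2)+O(\kappa).
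\end{gather*}
In particular $s\ge2-C\kappa$ for $\sigma_0/2\le\sigma\le\sigma_0$. Assume inductively that $s\ge1$ on $[0,T]\times[\sigma_0/2,\bar\sigma]$.

Take $x$ at time $t$ with $\sigma_0+C\le\sigma\le\bar\sigma$, and let $x_0$ be its initial position. Then $k(\sigma(x_0))=k(\sigma)(1+O(\kappa t))$. If the path has stayed in $\sigma\le\bar\sigma$ and both cutoffs equal $1$ at $x_0$, the equation for $\beta$ gives
$$
\omega(t,x)\ge k(\sigma)\big(\beta+ct(1-\beta^2)-C\kappa t\big).
$$
There are two exceptional sets.
\begin{itemize}
\item The points at which a cutoff acts have $|x_0|\le e^{-0.9\sigma}$. They occupy an area at most $Ce^{-3.6\sigma}$ in the shell at level $\sigma$, so they contribute $O(\kappa)$ to the strain in total.
\item Suppose the path has visited $|x|\le e^{-\bar\sigma}$. Since its last visit, $\dot x_1\ge-C\kappa|x|$ and $\dot x_2\le C\kappa|x|$. Hence its modulus has stayed below $3e^{-\sigma}$, and $x_2/|x|\le e^{\sigma-\bar\sigma}+C\kappa t$ at time $t$. These points contribute $O\big(k(\sigma)(e^{\sigma-\bar\sigma}+\kappa t)\big)$ per unit of $\sigma$.
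\end{itemize}
Integrating, we find for small $\kappa$ that
$$
s(t,\sigma)\ge2-C\kappa+c't\int_0^\sigma k\qquad(\sigma_0/2\le\sigma\le\bar\sigma).
$$
As $|\partial_\sigma s|\le C\kappa$, the inductive hypothesis extends to $\bar\sigma+1$. So this bound holds for all $\sigma\ge\sigma_0/2$.

We have $u(t,0)=0$, and for small $h$
$$
u_1(t,he_1)\ge\tfrac12c't\,k(\log\tfrac1h)\,h\log\tfrac1h .
$$
This is the first claim. The $x_1$-axis is invariant and $\sigma k(\sigma)\to\infty$. Integrating along the axis shows that the flow map $\eta$ satisfies $\eta_1(t,he_1)/h\to\infty$ for every $0<t\le T$, which is the second claim.\qed

\end{document}
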